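\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{conjecture}{Conjecture}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\tE}{\widetilde{\mathbb E}}
\newcommand{\dotp}[2]{\langle #1,#2\rangle}
\newcommand{\pn}[1]{\|#1\|_{\sim}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\title{Covariance estimation from heavy-tailed measurements\\ in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask how well the covariance matrix of a heavy-tailed vector in $\R^d$ can be estimated in the operator norm, in polynomial time and with exponentially small failure probability. For failure probability $2^{-d}$ and eight certifiably bounded moments, Cherapanamjeri, Hopkins, Kathuria, Raghavendra and Tripuraneni obtained the error $d^{3/4}/\sqrt n$ and asked whether it can be improved. We construct an estimator whose error, up to a factor $d^{\eps}$, is $\sqrt{d/n}+d/n^{3/4}$ under the same assumption, $d^{2/3}/\sqrt n$ under four certifiably bounded moments, and $d^{3/4}/\sqrt n$ under four moments with no certificate. The first two rates, and their analogues at other confidence levels, are optimal unless a noisy planted sparse vector can be detected efficiently in a range where low-degree polynomials provably fail. The estimator truncates the radial part of the data and then minimizes a semidefinite bound on the few largest terms of the empirical quadratic form.
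\end{abstract}

\section{Introduction.}

Let $X\in\R^d$ be a centered random vector with unknown covariance matrix $\Sigma=\E XX^T$, and let $X_1,\dots,X_n$ be i.i.d.\ copies of $X$. Given an integer $k\ge1$, we look for an estimator $\widehat\Sigma$ such that the operator norm $\|\widehat\Sigma-\Sigma\|$ is small outside an event of probability of order $e^{-k}$. The tails of $X$ are restricted only by the moment condition
\begin{equation}\label{eq:equiv}
\big(\E|\dotp Xu|^q\big)^{1/q}\le\kappa\big(\E\dotp Xu^2\big)^{1/2},\qquad u\in\R^d,
\end{equation}
where $q\ge4$. Write $r=\tr\Sigma/\|\Sigma\|\le d$ for the effective rank.

When $X$ is Gaussian and $n\ge r+k$, the sample covariance matrix has error of order
\begin{equation}\label{eq:gauss}
\|\Sigma\|\sqrt{\frac{r+k}{n}}.
\end{equation}
Mendelson and Zhivotovskiy \cite{MZ} showed that this rate remains attainable, up to a logarithm, under \eqref{eq:equiv} with $q=4$. The logarithm was removed by Abdalla and Zhivotovskiy \cite{AZ} and by Oliveira and Rico \cite{OR}. These estimators optimize over all directions in $\R^d$, and no polynomial-time implementation is known. In contrast, the Gaussian rate for the mean of a vector is attained in polynomial time \cite{Hop}. The truncation estimator of Minsker \cite{Min} is easy to compute, but its error $\|\Sigma\|\sqrt{r(k+\log d)/n}$ contains the product of $r$ and $k$.

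The best polynomial-time result that we know is due to Cherapanamjeri, Hopkins, Kathuria, Raghavendra and Tripuraneni \cite{CHKRT}. They assume that \eqref{eq:equiv} holds with $q=8$ and has a sum-of-squares certificate. For $\|\Sigma\|=O(1)$ they prove that, up to logarithmic factors,
\begin{equation}\label{eq:chkrt}
\|\widehat\Sigma-\Sigma\|\lesssim\frac{d^{3/4}}{\sqrt n}\qquad\text{with probability at least }1-2^{-d}.
\end{equation}
They also give evidence that their median-of-means approach cannot do better. They leave open whether \eqref{eq:gauss} can be reached efficiently, or whether instead ``$d^{3/4}/\sqrt n$ cannot be improved upon in polynomial time.''

We show that the answer lies between these two possibilities. Let $4\le q\le8$, and suppose that the fourth moments of $X$ are certifiably bounded. For every fixed $\eps>0$, we construct a polynomial-time estimator with error of order
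\begin{equation}\label{eq:ours}
d^{\eps}\,\|\Sigma\|\left(\sqrt{\frac{r+k}{n}}+\Big(\frac{(kr)^{2/3}}{n}\Big)^{1-2/q}\right);
\end{equation}
see Theorem \ref{thm:upper}. In the setting of \eqref{eq:chkrt}, the bracket is of order $\sqrt{d/n}+d/n^{3/4}$, which is the Gaussian rate as soon as $n\ge d^2$. Theorem \ref{thm:lower} shows that the second term of \eqref{eq:ours} cannot be reduced by a power of $d$ unless the noisy planted sparse vector problem is solvable beyond its conjectured computational threshold. The upper bound is unconditional. The lower bound is a reduction, and we prove hardness of the planted problem only for low-degree polynomials.

Our approach resembles the method that Goldstein, Minsker and Wei \cite{GMW} developed for the single index model. They truncate the radial part of each heavy-tailed summand. In the critical range of their chaining argument they also separate the few largest terms of a sum, whose number is tied to the confidence level, from the remaining terms, which concentrate. Our estimator involves a similar decomposition. After radial truncation, only the $2k$ largest terms of $\sum_i\dotp{X_i}u^2$ stand in the way of confidence $1-e^{-k}$, and we choose weights that minimize a computable upper bound on them.

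In \cite{GMW} the angular part of the data is uniform on the sphere. Here it is arbitrary, and most of the work goes into bounding the relaxation with only four moments. For Gaussian matrices, sum-of-squares bounds of this kind were found by Diakonikolas, Hopkins, Pensia and Tiegel \cite{DHPT}, who applied them to covariance estimation under adversarial contamination. The threshold $n\approx(kd)^{2/3}$ and the use of high matrix powers come from that work. We replace its graph-matrix estimates by a recursion that tolerates heavy tails (Lemma \ref{lem:chain}). The recursion iterates a matrix concentration inequality, as is done for matrix chaoses in \cite{BLNV}, and we remove large inner products by a variant of Tikhomirov's coloring argument \cite{Tik}. Reweighting a sample to make it stable, and certifying moments by sums of squares, are established tools of robust statistics \cite{DKP,KSS}.

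\section{Definitions and background material.}

We write $|x|$ for the Euclidean norm, $\|B\|$ and $\|B\|_F$ for the operator and Frobenius norms, $\dotp AB=\tr(A^TB)$, and $[n]=\{1,\dots,n\}$. The relation $A\preceq B$ means that $B-A$ is positive semidefinite.

\subsection{Moment classes.}

\begin{definition}[Moment class]
Let $4\le q\le8$, $\sigma>0$ and $1\le r\le d$. We write $X\in\mathcal M(q,\sigma,r)$ if
\[
\sup_{|u|=1}\big(\E|\dotp Xu|^q\big)^{1/q}\le\sigma\qquad\text{and}\qquad\big(\E|X|^q\big)^{1/q}\le\sigma\sqrt r.
\]
\end{definition}
By Minkowski's inequality, the first condition implies the second when $r=d$. Likewise, \eqref{eq:equiv} implies both conditions with $\sigma^2=\kappa^2\|\Sigma\|$ and any $r\ge\tr\Sigma/\|\Sigma\|$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:mom}
\E\dotp Xx^2\dotp Xy^2\le\sigma^4|x|^2|y|^2,\qquad\big\|\E|X|^2XX^T\big\|\le\sigma^4r.
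\end{equation}

\subsection{Pseudo-expectations.}

Consider polynomials in the variables $w=(w_1,\dots,w_n)$ and $u=(u_1,\dots,u_d)$.

\begin{definition}[Pseudo-expectation]
For integers $D\ge3$ and $K\ge1$, let $\mathcal P_{D,K}$ be the set of linear functionals $\tE$ on polynomials of degree at most $2D+2$ such that $\tE1=1$ and
\begin{align*}
&\tE p^2\ge0&&\text{if }\deg p\le D+1,\\
&\tE\big[(w_i^2-w_i)p\big]=\tE\big[(|u|^2-1)p\big]=0&&\text{if }\deg p\le2D,\ i\in[n],\\
&\tE\big[(K-\textstyle\sum_iw_i)p^2\big]\ge0&&\text{if }\deg p\le D.
\end{align*}
\end{definition}
This set is described by semidefinite constraints of size $(n+d)^{O(D)}$. It contains evaluation at $(\one_S,u)$ whenever $|S|\le K$ and $|u|=1$.

For vectors $f,g$ of polynomials of degree at most $D+1$, put $\dotp fg_\sim=\tE\dotp fg$ and $\pn f^2=\dotp ff_\sim$. This form is positive semidefinite, so the Cauchy--Schwarz inequality applies, and $\pn{Bf}\le\|B\|\pn f$ for every constant matrix $B$. If $\deg f\le D$, the constraints give
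\begin{equation}\label{eq:pe}
\pn{w_if}\le\pn f,\qquad\sum_i\pn{w_if}^2\le K\pn f^2.
\end{equation}

\begin{definition}[Certified kurtosis]
For $X\in\mathcal M(q,\sigma,r)$, set
\[
\Gamma=\max\Big\{1,\ \sigma^{-4}\sup_{\tE\in\mathcal P_{D,K}}\tE\big[\E\dotp Xu^4\big]\Big\}.
\]
\end{definition}
We call $X$ \emph{axially symmetric} if its law is invariant under all orthogonal maps that fix some unit vector $\theta$. The next lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{lem:gamma}
Let $X\in\mathcal M(q,\sigma,r)$, and let $h\in\{4,8\}$ satisfy $h\le q$.
\begin{enumerate}
\item[(a)] We always have $\Gamma\le\sqrt r$.
\item[(b)] If $\Gamma_0\ge1$ and $\Gamma_0^{h/4}\sigma^h|u|^h-\E\dotp Xu^h$ is a sum of squares, then $\Gamma\le\Gamma_0$.
\item[(c)] If $X$ is axially symmetric, then the hypothesis of \textup{(b)} holds with $\Gamma_0=4$.
\end{enumerate}
\end{lemma}
We claim no novelty for part (a). To our recollection, an estimate of the same order appears in work of Hopkins and Tiegel on approximation of the $2\to q$ norm.

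\subsection{Planted sparse vectors.}

Fix $\eta\in(0,1/2]$. For $\eta'\in[0,1]$, let $\beta$ take each of the values $\pm\eta^{-1/2}$ with probability $\eta'/2$ and vanish otherwise. For a unit vector $\theta$, let $G_{\theta,\eta'}$ be the law of
\[
\frac{g+\beta}{\sqrt2}\,\theta+g_\perp,
\]
where $g\sim\mathcal N(0,1)$, $g_\perp$ is standard Gaussian on $\theta^\perp$, and $g,\beta,g_\perp$ are independent. For $\eta'=\eta$ the covariance matrix is the identity.

\begin{definition}[Noisy planted sparse vector]
In the testing problem $\mathrm{PSV}(m,d,\eta)$, one observes $m$ vectors in $\R^d$. Under $H_0$ they are i.i.d.\ $\mathcal N(0,I)$. Under $H_1$, a vector $\theta$ is drawn uniformly from the sphere and the observations are i.i.d.\ $G_{\theta,\eta}$.
\end{definition}
Known efficient methods for finding a planted sparse vector in the presence of noise require $\eta d\lesssim\sqrt m$ when $m\ge d$; see \cite{HSSS,MW}. The Gaussian term $g$ matters, since the noiseless problem can be solved by lattice reduction \cite{ZSWB}. We use the expected hardness in the following form.

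\begin{conjecture}\label{conj}
Fix $c>0$. If $\eta d\ge d^c\sqrt{m+d}$ and $d\to\infty$, then no randomized polynomial-time test for $\mathrm{PSV}(m,d,\eta)$ has error probabilities summing to at most $1/4$.
\end{conjecture}
Its low-degree version is a theorem. The following calculation goes back to Mao and Wein \cite{MW}, and we include it in Appendix \ref{app}.

\begin{lemma}\label{lem:lowdeg}
Suppose that $\eta d\ge L\sqrt{m+d}$ with $L\ge4$. Then every polynomial $\psi$ of the observations with $\deg\psi\le L^{1/6}$ satisfies
$|\E_{H_1}\psi-\E_{H_0}\psi|^2\le(e^{2/L}-1)\operatorname{Var}_{H_0}\psi$.
\end{lemma}

\section{Main results.}

Fix $\eps>0$. Let $\ell$ be the smallest even integer with $\ell\ge4/\eps$, and let $D=\ell^3+\ell$. The letter $C$ denotes a constant that depends only on $\eps$ and may change from line to line.

\subsection{Description of the estimator.}

The estimator takes $r$ and $k$ as inputs; one may always use $r=d$. It does not depend on $\sigma$, $q$ or $\Gamma$. Put
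\[
K=2k,\qquad s=\big\lceil r+k+(kr)^{2/3}\big\rceil.
\]
If $n<8s$, set $\widehat\Sigma=0$. Otherwise, let $\mathcal T\subset[n]$ index the $6s$ observations of largest norm, and define
\[
\mathcal W=\Big\{\alpha\in[0,1]^n:\ \alpha_i=0\text{ for }i\in\mathcal T,\quad\sum_{i\notin\mathcal T}(1-\alpha_i)\le K\Big\}.
\]
For $x=(x_1,\dots,x_n)\in(\R^d)^n$, consider the loss
\begin{equation}\label{eq:F}
F(\alpha;x)=\sup_{\tE\in\mathcal P_{D,K}}\sum_{i=1}^n\alpha_i\,\tE\big[w_i\dotp{x_i}u^2\big].
\end{equation}
Each summand is nonnegative, because $w_i$ may be replaced by $w_i^2$. The loss dominates the sum of the $K$ largest numbers $\alpha_i\dotp{x_i}u^2$, for every unit vector $u$. Writing $\mathbf X=(X_1,\dots,X_n)$, we set
\begin{equation}\label{eq:est}
\widehat\alpha\in\operatorname*{argmin}_{\alpha\in\mathcal W}F(\alpha;\mathbf X),\qquad\widehat\Sigma=\frac1n\sum_{i=1}^n\widehat\alpha_iX_iX_i^T.
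\end{equation}

\begin{remark}[Computation]
Problem \eqref{eq:est} is a bilinear saddle-point problem over a polytope and a compact spectrahedron, hence a semidefinite program of size $(n+d)^{O(D)}$. The proof tolerates an additive error $\max_{i\notin\mathcal T}|X_i|^2$ in the minimization, so inverse-polynomial accuracy suffices. The running time is polynomial for fixed $\eps$, but the exponent is large and we make no claim of practicality.
\end{remark}

\subsection{Performance guarantees and their optimality.}

\begin{theorem}\label{thm:upper}
Suppose that $X\in\mathcal M(q,\sigma,r)$ and $\Sigma=\E XX^T$. For all $n,k\ge1$, with probability at least $1-6e^{-k}$,
\[
\|\widehat\Sigma-\Sigma\|\le C\sigma^2d^{\eps}\left(\sqrt{\frac{r+\Gamma k}{n}}+\Big(\frac{(kr)^{2/3}}{n}\Big)^{1-2/q}\right).
\]
\end{theorem}

Since $(kr)^{1/3}=(\sqrt r)^{1/3}(r^{1/4}\sqrt k)^{2/3}$, Lemma \ref{lem:gamma}(a) yields a bound that needs no certificate.

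\begin{corollary}\label{cor}
If $X\in\mathcal M(4,\sigma,r)$, then with probability at least $1-6e^{-k}$,
\[
\|\widehat\Sigma-\Sigma\|\le C\sigma^2d^{\eps}\sqrt{\frac{r+k\sqrt r}{n}}.
\]
\end{corollary}

Our second result explains the last term in Theorem \ref{thm:upper}.

\begin{theorem}\label{thm:lower}
There is an absolute constant $\sigma_0$ with the following property. Let $4\le q\le8$ and $0<\eps<1/2$, let $d\ge d_0(\eps)$, and suppose that
\[
\sqrt d\le k\le d^{2-3\eps},\qquad n\ge(kd)^{2/3}.
\]
Assume that an estimator $\Sigma'$ satisfies
\begin{equation}\label{eq:toogood}
\Prob\left(\|\Sigma'-\Sigma\|>d^{-\eps}\Big(\frac{(kd)^{2/3}}{n}\Big)^{1-2/q}\right)\le e^{-k}
\end{equation}
for every centered, axially symmetric $X\in\mathcal M(q,\sigma_0,d)$ with $I/2\preceq\Sigma\preceq2I$. Then there are $m$ and $\eta\le1/2$ with $\eta d\ge d^{\eps/2}\sqrt{m+d}$ for which one call to $\Sigma'$, together with $\mathrm{poly}(n,d)$ further operations, solves $\mathrm{PSV}(m,d,\eta)$ with error probabilities summing to at most $1/4$.
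\end{theorem}

\begin{remark}
\begin{enumerate}
\item For $k$ outside the stated range, $(kd)^{2/3}\le d^\eps(d+k)$. The second term of Theorem \ref{thm:upper} is then at most $d^\eps$ times the Gaussian rate, provided that $n\ge d+k$, and no estimator can beat the Gaussian rate. Thus, under Conjecture \ref{conj}, the two theorems determine the best polynomial-time rate up to factors $d^{O(\eps)}$ when $\Gamma=O(1)$, $r=d$ and $s\le n\le d^{O(1)}$.
\item By Lemma \ref{lem:gamma}(c), the distributions in Theorem \ref{thm:lower} have $\Gamma\le4$. For $q=8$ they have certifiably bounded eighth moments, as required in \cite{CHKRT}.
\item Under four moments with no certificate, and with $r=d$, the Gaussian rate is attained up to $d^\eps$ for $k\le\sqrt d$. Under Conjecture \ref{conj}, a power of $d$ is lost for $k=d^\gamma$ with $1/2<\gamma<2$. We do not determine that power: at $k=d$, the best error lies between $d^{2/3}/\sqrt n$ and $d^{3/4}/\sqrt n$.
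\item If the mean is unknown, one can apply the estimator to $(X_{2i}-X_{2i-1})/\sqrt2$. This affects only the constants.
\end{enumerate}
\end{remark}

\subsection{Examples.}

We take $\sigma=O(1)$ and $r=d$, and omit factors $d^\eps$.

\smallskip\noindent\textbf{Eight certifiable moments.} Here $\Gamma=O(1)$ by Lemma \ref{lem:gamma}(b), and Theorem \ref{thm:upper} gives
\[
\|\widehat\Sigma-\Sigma\|\lesssim\sqrt{\frac{d+k}{n}}+\frac{\sqrt{kd}}{n^{3/4}}.
\]
This is the Gaussian rate when $n\ge\min(k,d)^2$. For $k=d$, the error is small once $n\gg d^{4/3}$, whereas \eqref{eq:chkrt} requires $n\gg d^{3/2}$.

\smallskip\noindent\textbf{Single index model with an even link.} Let $z$ be spherically symmetric, and let $y\ge0$ be a function of $\dotp z\theta$ and independent noise. If the link is even, as in phase retrieval, the vector $\E yz$ used in \cite{GMW} vanishes, and it is natural to estimate $\E yzz^T$ instead. The vector $X=\sqrt y\,z$ is axially symmetric. Four moments of $X$ therefore give the error $\big(\sqrt d+\sqrt k+(kd)^{1/3}\big)/\sqrt n$.

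\section{Proofs.}

\subsection{Preliminaries.}

We use three standard inequalities. The first follows from the matrix Bernstein inequality \cite[Theorem 1.4]{Tropp}, applied after centering in case (ii).

\begin{lemma}[Matrix Bernstein inequality]\label{lem:bern}
Let $\Xi_i$ be finitely many independent symmetric $h\times h$ matrices with $\|\Xi_i\|\le a$. Suppose that either \textup{(i)} $\E\Xi_i=0$ and $\|\sum\E\Xi_i^2\|\le a^2$, or \textup{(ii)} $\Xi_i\succeq0$ and $\|\sum\E\Xi_i\|\le a$. Then
\[
\Prob\Big(\Big\|\sum\Xi_i\Big\|>4ax\Big)\le2he^{-x},\qquad x\ge1.
\]
In particular, $\E\|\sum\Xi_i\|\le Ca\log(2h)$.
\end{lemma}

\begin{lemma}[Talagrand's inequality; see \cite{Bou}]\label{lem:bous}
Let $\mathcal F$ be a separable class of functions with $0\le f\le\tau$ and $\E f(X)^2\le1$, and let $Z=\sup_{f\in\mathcal F}|\sum_{i\le n}(f(X_i)-\E f(X))|$. With probability at least $1-e^{-k}$, we have $Z\le C(\E Z+\sqrt{nk}+\tau k)$.
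\end{lemma}

\begin{lemma}[Control by two points; Theorem 3.1.1 of \cite{Tal}]\label{lem:two}
Suppose that $\Prob(\mathbf X\in\mathcal A)\ge1/2$. With probability at least $1-4\cdot2^{-K}$, there exist $x',x''\in\mathcal A$ such that $X_i\in\{x_i',x_i''\}$ for all but at most $K$ indices $i$.
\end{lemma}

We also recall that a binomial variable with mean at most $\mu$ reaches a level $x\ge6\mu$ with probability at most $2^{-x}$.

\subsection{Roadmap of the proof of Theorem \ref{thm:upper}.}

We deduce the theorem from Lemmas \ref{lem:trunc} and \ref{lem:head}, which are proved in Sections \ref{sec:trunc} and \ref{sec:head}. By scaling, assume that $\sigma=1$. If $n<8s$, the claim follows from $\|\Sigma\|\le1$, so let $n\ge8s$. Define
\[
\tau=(n/s)^{2/q},\qquad\Delta=\sqrt{\frac{r+\Gamma k}{n}}+\Big(\frac sn\Big)^{1-2/q}.
\]
Since $r+k\le n$ and $1-2/q\ge1/2$, it is enough to bound the error by $Cd^\eps\Delta$. Note that
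\begin{equation}\label{eq:levels}
\Prob(|X|^2>r\tau)\le s/n,\qquad r\tau\le\sqrt{rn},\qquad s\tau\le n\Delta.
\end{equation}
For $x\in\R^d$ and $|u|=1$, put
\[
\bar x=x\,\one\{|x|^2\le r\tau\},\qquad f_u(x)=\min\{\dotp{\bar x}u^2,\tau\},\qquad g_u(x)=\dotp{\bar x}u^2-f_u(x).
\]
For $x\in(\R^d)^n$ and $I\subseteq[n]$, let
\[
\Phi(x;I)=F(\one_I;\bar x_1,\dots,\bar x_n)+\sup_{|u|=1}\sum_{i\in I}g_u(x_i).
\]
This quantity depends only on $(x_i)_{i\in I}$, and it is increasing and subadditive in $I$.

By Lemma \ref{lem:head}, Lemma \ref{lem:trunc}(a) and Markov's inequality, the set $\mathcal A=\{x:\Phi(x;[n])\le t\}$ has probability at least $1/2$ for $t=Cd^\eps n\Delta$. Lemma \ref{lem:two} and subadditivity now show that, with probability at least $1-4e^{-k}$, there is a set $\mathcal B\subset[n]$ such that
\begin{equation}\label{eq:bad}
|\mathcal B|\le K,\qquad\Phi(\mathbf X;\mathcal B^c)\le2t.
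\end{equation}
By \eqref{eq:levels}, with probability at least $1-2^{-6s}\ge1-e^{-k}$ we also have $X_i=\bar X_i$ for all $i\notin\mathcal T$. We work on the intersection of these two events with the event of Lemma \ref{lem:trunc}(b).

The indicator of $(\mathcal B\cup\mathcal T)^c$ belongs to $\mathcal W$, so $F(\widehat\alpha;\mathbf X)\le2t$. Evaluation at $(\one_{\mathcal B},u)$ in \eqref{eq:F} gives $\sum_{i\in\mathcal B}\widehat\alpha_i\dotp{X_i}u^2\le2t$ for every unit vector $u$. Now write
\[
n\dotp u{\widehat\Sigma u}=\sum_if_u(X_i)-\sum_i(1-\widehat\alpha_i)f_u(X_i)+\sum_i\widehat\alpha_ig_u(X_i).
\]
The first sum is within $Cn\Delta\log(2d)$ of $n\dotp u{\Sigma u}$, by Lemma \ref{lem:trunc}(b). The second lies between $0$ and $8s\tau\le8n\Delta$. The third is nonnegative, and each of the sets $\mathcal B$ and $\mathcal B^c$ contributes at most $2t$ to it. Taking the supremum over $u$ proves the theorem. \qed

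\subsection{Proof of Theorem \ref{thm:lower}.}

The argument rests on a familiar change of measure: an estimator with failure probability $e^{-k}$ must tolerate perturbations whose relative entropy is a small multiple of $k$. Hidden non-Gaussian directions were used for lower bounds under adversarial contamination in \cite{DKS,DHPT}.

Set
\[
m=\big\lfloor d^{-\eps}(kd)^{2/3}\big\rfloor,\qquad\eta=\frac{k}{8m\log d},\qquad p=\frac m{2n}\le\frac12.
\]
For large $d$, the assumptions on $k$ give $m\ge d^{1-\eps}/2$ and $\eta\le1/2$, as well as
\[
\eta\sqrt d\ge\frac{d^{\eps}}{8\log d},\qquad\frac{\eta d}{\sqrt m}\ge\frac{d^{3\eps/2}}{8\log d}.
\]
Hence $\eta d\ge d^{\eps/2}\sqrt{m+d}$ and $\eta\ge d^{-1/2}$.

Given a law $G$, let $\mathcal L(G)$ be the law of a vector that equals $p^{-1/q}$ times a draw from $G$ with probability $p$, and is standard Gaussian otherwise. Put
\[
P_0=\mathcal L(\mathcal N(0,I)),\qquad P_\theta=\mathcal L(G_{\theta,\eta^4}),\qquad Q_\theta=\mathcal L(G_{\theta,\eta}).
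\]
The laws $P_0$ and $P_\theta$ are centered and axially symmetric. They belong to $\mathcal M(q,\sigma_0,d)$, because $\E\beta^8=1$ when $\eta'=\eta^4$. Their covariance matrices are
\[
\Sigma_0=(1-p+p^{1-2/q})I,\qquad\Sigma_\theta=\Sigma_0-\tfrac12(1-\eta^3)p^{1-2/q}\theta\theta^T.
\]
Both lie between $I/2$ and $2I$, and $\|\Sigma_0-\Sigma_\theta\|\ge p^{1-2/q}/4$. The error allowed in \eqref{eq:toogood} is at most $d^{-\eps}(4d^\eps p)^{1-2/q}$, which is less than $p^{1-2/q}/8$ for large $d$.

From $m$ draws of an unknown law $G$ we can simulate $n$ draws of $\mathcal L(G)$, unless more than $m$ of the $n$ coin tosses call for $G$. This happens with probability at most $e^{-m/6}$. We apply $\Sigma'$ to the simulated sample and reject $H_0$ if $\|\Sigma'-\Sigma_0\|\ge p^{1-2/q}/8$.

Under $H_0$ the sample comes from $P_0$, and the test errs with probability at most $e^{-k}+e^{-m/6}$. Under $H_1$, given $\theta$, the sample comes from $Q_\theta$. Let $E$ be the event that $\|\Sigma'-\Sigma_\theta\|\ge p^{1-2/q}/8$, so that $P_\theta^{\otimes n}(E)\le e^{-k}$. The laws $P_\theta$ and $Q_\theta$ differ only in the probability that $\beta\neq0$. By the data processing inequality,
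\[
\mathrm{KL}(Q_\theta^{\otimes n}\,\|\,P_\theta^{\otimes n})\le np\,\eta\log(\eta/\eta^4)\le\frac m2\cdot\eta\cdot\frac32\log d=\frac{3k}{32}.
\]
The inequality $Q(E)\log(1/P(E))\le\mathrm{KL}(Q\|P)+\log2$ gives $Q_\theta^{\otimes n}(E)\le3/32+(\log2)/k$. Outside $E$ the test rejects $H_0$. The two error probabilities therefore sum to at most $1/4$ for large $d$. \qed

\subsection{Bias and fluctuations of the truncated process.}\label{sec:trunc}

We return to the notation of the proof of Theorem \ref{thm:upper}.

\begin{lemma}\label{lem:trunc}
\textup{(a)} $\E\sup_{|u|=1}\sum_ig_u(X_i)\le Cn\Delta\log(2d)$.

\noindent\textup{(b)} With probability at least $1-e^{-k}$,
$\sup_{|u|=1}\big|\sum_if_u(X_i)-n\dotp u{\Sigma u}\big|\le Cn\Delta\log(2d)$.
\end{lemma}

\begin{proof}
The moment assumption, H\"older's inequality and \eqref{eq:levels} give
\[
\E g_u(X)\le\tau^{1-q/2}=(s/n)^{1-2/q},\qquad\E\dotp Xu^2\one\{|X|^2>r\tau\}\le(s/n)^{1-2/q}.
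\]
Thus $\E g_u(X)\le\Delta$ and $|\E f_u(X)-\dotp u{\Sigma u}|\le2\Delta$.

Both $f_u$ and $g_u$ are $1$-Lipschitz functions of $\dotp{\bar x}u^2$ that vanish at zero. Let $\phi_u$ stand for either of them, and let $\epsilon_i$ be independent random signs. Symmetrization and contraction \cite[Lemma 6.3 and Theorem 4.12]{LT} yield
\[
\E\sup_{|u|=1}\Big|\sum_i\big(\phi_u(X_i)-\E\phi_u(X)\big)\Big|\le4\,\E\Big\|\sum_i\epsilon_i\bar X_i\bar X_i^T\Big\|\le C\sqrt{rn}\log(2d).
\]
The last step is Lemma \ref{lem:bern}(i) with $a=\sqrt{rn}$, which applies by \eqref{eq:mom} and \eqref{eq:levels}. This proves (a). Part (b) follows from Lemma \ref{lem:bous}, since $\E f_u(X)^2\le1$ and $\tau k\le\tau s\le n\Delta$.
\end{proof}

\subsection{Certifying the largest terms.}\label{sec:head}

It remains to prove the following bound. Because of Lemma \ref{lem:two}, it is needed only with constant probability.

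\begin{lemma}\label{lem:head}
With probability at least $3/4$, $F(\one_{[n]};\bar X_1,\dots,\bar X_n)\le Cd^\eps n\Delta$.
\end{lemma}

We will divide the observations into shells according to their norms. A single shell, after rescaling, is covered by the next lemma.

\begin{lemma}\label{lem:shell}
Let $Y,Y_1,\dots,Y_N\in\R^d$ be i.i.d., with $N\le n$. Suppose that for some $b\ge1$,
\begin{equation}\label{eq:shell}
|Y|^2\le b\quad\text{a.s.},\qquad N\,\E\dotp Yy^4\le|y|^4\quad\text{for all }y\in\R^d.
\end{equation}
Let $M\ge\max\{N,d,b,M_0(\ell)\}$ and $\rho=\|\sum_i|Y_i|^2Y_iY_i^T\|$. With probability at least $1-1/M$, every $\tE\in\mathcal P_{D,K}$ satisfies
\[
\tE\sum_{i\le N}w_i\dotp{Y_i}u^2\le CM^{1/\ell}\log^3M\,\Big(Kb+\rho+KN\,\tE\big[\E\dotp Yu^4\big]\Big)^{1/2}.
\]
\end{lemma}

Its proof occupies the next three subsections.

\subsubsection{Splitting the rank-one matrices.}

Define a positive semidefinite operator on $d\times d$ matrices by $\mathcal SB=N\,\E\dotp{YY^T}BYY^T$. Its range consists of symmetric matrices. By \eqref{eq:shell} and the Cauchy--Schwarz inequality,
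\begin{equation}\label{eq:inj}
\dotp{xy^T}{\mathcal S(xy^T)}=N\,\E\dotp Yx^2\dotp Yy^2\le|x|^2|y|^2.
\end{equation}
Let $\Pi$ be the spectral projection of $\mathcal S$ for the eigenvalues larger than $b$. For $|y|^2\le b$, put
\[
T_y=\Pi(yy^T),\qquad Z_y=yy^T-T_y,\qquad\zeta_y=\mathcal S^{-1/2}T_y.
\]
We abbreviate $T_{Y_i},Z_{Y_i},\zeta_{Y_i}$ to $T_i,Z_i,\zeta_i$.

\begin{lemma}\label{lem:split}
For $|y|^2\le b$, we have $\|\zeta_y\|_F\le1$, $\|T_y\|\le1$ and $\|Z_y\|_F\le b$. Moreover,
\begin{align}
N\,\E\dotp{Z_Y}B^2&\le b\|B\|_F^2&&\text{for every matrix }B,\label{eq:low1}\\
N\,\E Z_YBZ_Y&\preceq(\tr B)\,I&&\text{for every }B\succeq0.\label{eq:low2}
\end{align}
\end{lemma}

\begin{proof}
On the range of $\Pi$ we have $\mathcal S^{-1}\preceq b^{-2}\mathcal S$. Hence $\|\zeta_y\|_F^2\le b^{-2}\dotp{yy^T}{\mathcal S(yy^T)}\le1$ by \eqref{eq:inj}. For unit vectors $x,x'$, the same inequality gives $\dotp x{T_yx'}=\dotp{\mathcal S^{1/2}(xx'^T)}{\zeta_y}\le1$. The bound on $Z_y$ holds because $\mathrm{Id}-\Pi$ is an orthogonal projection.

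Next, $N\E\dotp{Z_Y}B^2=\dotp B{\mathcal S(\mathrm{Id}-\Pi)B}$. This is at most $b\|B\|_F^2$, which proves \eqref{eq:low1}. It is also at most $\dotp B{\mathcal SB}$, so $N\E\dotp x{Z_Yx'}^2\le|x|^2|x'|^2$ for all $x,x'$. This is \eqref{eq:low2} for matrices of rank one, and the general case follows by linearity.
\end{proof}

The matrices $T_i$ can be handled at once. Regarded as vectors, the $\zeta_i$ satisfy $\sum_i\E\,\zeta_i\otimes\zeta_i=\Pi$. By Lemma \ref{lem:bern}(ii), $\|\sum_i\zeta_i\otimes\zeta_i\|\le C\log M$ with probability at least $1-M^{-2}$. On this event, for every $\tE$,
\begin{equation}\label{eq:top}
\tE\sum_iw_i\dotp u{T_iu}\le\Big(K\,\tE\sum_i\dotp{\zeta_i}{\mathcal S^{1/2}(uu^T)}^2\Big)^{1/2}\le C\Big(KN\log M\cdot\tE\big[\E\dotp Yu^4\big]\Big)^{1/2}.
\end{equation}

\subsubsection{Products along a chain.}

Let $J_1,\dots,J_\ell\subseteq[N]$ be disjoint deterministic sets. Put $I_1=J_1$ and
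\[
I_t=\{i\in J_t:\ \dotp{Y_i}{Y_j}^2\le b\text{ for all }j\in J_{t-1}\},\qquad2\le t\le\ell.
\]
Define a matrix $\mathbf V$ with rows indexed by $(a,i_1,i_3,\dots,i_{\ell-1})$ and columns indexed by $(a',i_2,i_4,\dots,i_\ell)$, where $a,a'\in[d]$ and $i_t\in[N]$. Its entry is $(Z_{i_1}Z_{i_2}\cdots Z_{i_\ell})_{a'a}$ if $i_t\in I_t$ for all $t$, and zero otherwise.

\begin{lemma}\label{lem:chain}
With probability at least $1-M^{-3}$, $\|\mathbf V\|^2\le b\,(Cb\log M)^\ell$.
\end{lemma}

\begin{proof}
Define matrix-valued linear functions of $y\in\R^d$ recursively. Let $V_0(y)=y^T$, and let $V_t(y)$ be the row of $N$ blocks
\[
V_t(y)=\Big[\one\{i\in I_t\}\,V_{t-1}(Z_iy)^T\Big]_{i\le N}.
\]
Write $V_{t,a}=V_t(e_a)$, where $e_a$ are the standard basis vectors, and set
\[
\mathcal R_t[B]=\sum_{a,a'}B_{aa'}V_{t,a}V_{t,a'}^T,\qquad\mathcal C_t[B]=\sum_{a,a'}B_{aa'}V_{t,a}^TV_{t,a'}.
\]
These linear maps preserve the semidefinite order, and $\|\mathcal R_t[yy^T]\|=\|\mathcal C_t[yy^T]\|=\|V_t(y)\|^2$. The matrix $\mathbf V$ is obtained by stacking $V_{\ell,1},\dots,V_{\ell,d}$, so $\|\mathbf V\|^2=\|\mathcal C_\ell[I]\|$.

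Let $\mathsf M_i=[V_{t-1}(Z_ie_a)]_{a\le d}$, again a row of blocks. The definition of $V_t$ gives
\begin{equation}\label{eq:rec}
\mathcal R_t[B]=\sum_{i\in I_t}\mathcal C_{t-1}[Z_iBZ_i],\qquad\|\mathcal C_t[I]\|=\Big\|\sum_{i\in I_t}\mathsf M_i^T\mathsf M_i\Big\|.
\end{equation}
For the second identity, observe that the $(i,j)$ block of $\mathcal C_t[I]$ is $\mathsf M_i\mathsf M_j^T$ when $i,j\in I_t$, and is zero otherwise.

Put $x=(\ell+8)\log M$ and $\gamma_t=b(40xb)^t$. Call a vector $y$ with $|y|^2\le b$ \emph{$t$-regular} if
\[
\|\mathcal R_t[B]\|\le\gamma_t\quad\text{for both }B=yy^T\text{ and }B=Z_y^2/b.
\]
Both matrices $B$ have trace at most $b$. Let $\mathcal E_t$ be the event that $\|\mathcal C_t[I]\|\le\gamma_t$ and that $Y_j$ is $t$-regular for every $j\in I_{t+1}$, where $I_{\ell+1}=J_{\ell+1}=\emptyset$. The event $\mathcal E_0$ always holds, since $\mathcal C_0[I]=I$ and $\mathcal R_0[B]=\tr B$.

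We now bound $\Prob(\mathcal E_{t-1}\setminus\mathcal E_t)$. Condition on the vectors indexed by $J_1\cup\dots\cup J_{t-1}$. This fixes $V_{t-1}$, and we may assume that $\|\mathcal C_{t-1}[I]\|\le\gamma_{t-1}$. For $i\in J_t$, let $\delta_i$ be the indicator that $Y_i$ is $(t-1)$-regular. Under the conditioning, $\delta_i$ is a function of $Y_i$ alone.

\emph{The bound on $\mathcal C_t[I]$.} Since $\mathsf M_i\mathsf M_i^T=\mathcal R_{t-1}[Z_i^2]$, we have $\delta_i\|\mathsf M_i\|^2\le b\gamma_{t-1}$. For a block vector $z=(z_a)_{a\le d}$, apply \eqref{eq:low1} to each coordinate of $\mathsf M_iz=\sum_{a,a'}(Z_i)_{a'a}V_{t-1,a'}z_a$. This gives
\[
\sum_{i\in J_t}\E|\mathsf M_iz|^2\le b\sum_{a,a'}|V_{t-1,a'}z_a|^2\le b\gamma_{t-1}|z|^2.
\]
All matrices involved have size at most $M^{\ell+2}$. By Lemma \ref{lem:bern}(ii), outside an event of probability $2M^{-6}$,
\begin{equation}\label{eq:sum1}
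\Big\|\sum_{i\in J_t}\delta_i\mathsf M_i^T\mathsf M_i\Big\|\le\gamma_t.
\end{equation}

\emph{Regularity of the next group.} Fix $j\in J_{t+1}$ and condition also on $y=Y_j$. Let $B$ be either $yy^T$ or $Z_y^2/b$. We claim that
\begin{equation}\label{eq:incoh}
\dotp{Y_i}y^2\le b\quad\Longrightarrow\quad Z_iBZ_i\preceq8b\,Y_iY_i^T+2b\,I.
\end{equation}
Indeed, the identity $Z_i=Y_iY_i^T-T_i$ gives
\[
Z_iBZ_i\preceq2\dotp{Y_i}{BY_i}Y_iY_i^T+2T_iBT_i,
\]
and $\|T_iBT_i\|\le\tr B\le b$. For $B=yy^T$ we have $\dotp{Y_i}{BY_i}\le b$. For $B=Z_y^2/b$ we have $\dotp{Y_i}{BY_i}\le4b$, because $|Z_yY_i|\le|y|\,|\dotp y{Y_i}|+|Y_i|\le2b$. This proves \eqref{eq:incoh}.

It follows that the independent positive semidefinite matrices
\[
\Xi_i=\delta_i\,\one\{\dotp{Y_i}y^2\le b\}\;\mathcal C_{t-1}[Z_iBZ_i],\qquad i\in J_t,
\]
have norm at most $10b\gamma_{t-1}$. By \eqref{eq:low2}, $\sum_i\E\Xi_i\preceq b\,\mathcal C_{t-1}[I]$. Lemma \ref{lem:bern}(ii) shows that, outside an event of probability $2M^{-6}$,
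\begin{equation}\label{eq:sum2}
\Big\|\sum_{i\in J_t}\Xi_i\Big\|\le40xb\gamma_{t-1}=\gamma_t.
\end{equation}

On $\mathcal E_{t-1}$ we have $\delta_i=1$ for all $i\in I_t$. If $j\in I_{t+1}$, the second indicator in $\Xi_i$ also equals one. Thus the sums in \eqref{eq:rec} are dominated by those in \eqref{eq:sum1} and \eqref{eq:sum2}, and these bounds imply $\mathcal E_t$. A union bound over $t$, $j$ and $B$ gives $\Prob(\mathcal E_\ell^c)\le2\ell(2N+1)M^{-6}\le M^{-3}$.
\end{proof}

\subsubsection{Finishing the proof of Lemma \ref{lem:shell}.}

Put $\lambda=(Kb+\rho)^{1/2}$. In view of \eqref{eq:top}, it suffices to show that with probability at least $1-3M^{-2}$,
\begin{equation}\label{eq:goal}
\tE\sum_{i\le N}w_i\dotp u{Z_iu}\le C\lambda M^{1/\ell}\log^3M\qquad\text{for every }\tE\in\mathcal P_{D,K}.
\end{equation}

\emph{Step 1: coloring.} Join distinct $i,j\in[N]$ by an edge if $\dotp{Y_i}{Y_j}^2>b$. Given $Y_i$, the degree of $i$ is binomial with mean at most $|Y_i|^4/b^2\le1$. So, with probability at least $1-M^{-2}$, all degrees are at most $\nu=\lceil6\log M\rceil$.

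Independently of the data, draw $H=\lceil3e(\nu+1)\log M\rceil$ sets $U_1,\dots,U_H$, each containing every index independently with probability $1/(\nu+1)$. A vertex of degree at most $\nu$ belongs to $U_h$ and has no neighbor in $U_h$ with probability at least $1/(e(\nu+1))$. Outside a further event of probability $M^{-2}$, we therefore obtain a partition $[N]=S_1\cup\dots\cup S_H$ in which $S_h\subseteq U_h$ and no vertex of $S_h$ has a neighbor in $U_h$.

Let $\chi_1,\dots,\chi_N$ be independent labels, uniform on $[\ell]$. For each $h$, Lemma \ref{lem:chain} applies to the sets $J_t=\{i\in U_h:\chi_i=t\}$, which are independent of the data. By Markov's inequality, outside an event of probability $4HM^{-3}\le M^{-2}$, the data and the sets $U_h$ have the following property: for each $h$, the conclusion of Lemma \ref{lem:chain} holds with probability at least $3/4$ over the labels.

Fix such data and sets, a pseudo-expectation $\tE$, and one class $S=S_h$. By construction, $S\cap J_t\subseteq I_t$ for every choice of labels. Put $A=\sum_{i\in S}w_iZ_i$. As $H\le C\log^2M$, inequality \eqref{eq:goal} will follow from
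\begin{equation}\label{eq:class}
\dotp u{Au}_\sim\le C\lambda M^{1/\ell}\log M.
\end{equation}

\emph{Step 2: choice of a degree.} For $1\le j\le\ell^3+1$, let $\mathcal H_j$ be the space of $\R^d$-valued polynomials of degree at most $j$ in $w_1,\dots,w_N,u$. For $f\in\mathcal H_j$, \eqref{eq:pe} and $\|T_i\|\le1$ give
\begin{equation}\label{eq:var}
\sum_{i\le N}\pn{w_iZ_if}^2\le2\sum_{i\le N}\pn{Y_iY_i^Tf}^2+2\sum_{i\le N}\pn{w_if}^2\le2\lambda^2\pn f^2.
\end{equation}
Define
\[
z_j=\sup\{\dotp g{Af}_\sim:\ f,g\in\mathcal H_j,\ \pn f\le1,\ \pn g\le1\}.
\]
The sequence $z_j$ is nondecreasing, and $\dotp u{Au}_\sim\le z_1$. By \eqref{eq:var}, $z_j\le\sqrt{2N}\lambda\le M\lambda$. If $z_1\le\lambda$, then \eqref{eq:class} holds. Otherwise, the pigeonhole principle provides $j\in\{1,1+\ell,\dots,1+(\ell^2-1)\ell\}$ such that
\begin{equation}\label{eq:pigeon}
z_{j+\ell}\le M^{1/\ell^2}z_j.
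\end{equation}

Let $\mathcal H$ be the Euclidean space obtained from $\mathcal H_{j+\ell}$ by factoring out the null vectors of $\pn\cdot$. Its dimension is at most $M^C$. The formula $\dotp g{\mathsf B_if}_\sim=\dotp g{w_iZ_if}_\sim$ defines self-adjoint operators $\mathsf B_i$ on $\mathcal H$, and \eqref{eq:var} gives $\|\sum_i\mathsf B_i^2\|\le2\lambda^2$. If $\deg f<j+\ell$, then $\mathsf B_if$ is simply $w_iZ_if$.

The operator $\mathsf A=\sum_{i\in S}\mathsf B_i$ has norm $z_{j+\ell}$. Choose $f\in\mathcal H_j$ with $\pn f=1$ and $\pn{\mathsf Af}\ge z_j$. The spectral theorem and Jensen's inequality imply that
\begin{equation}\label{eq:power}
\pn{\mathsf A^\ell f}\ge z_j^\ell.
\end{equation}

\emph{Step 3: decoupling.} Put $\mathsf A_t=\ell\sum_{i\in S\cap J_t}\mathsf B_i$. Then
\[
\mathsf A_t-\mathsf A=\sum_{i\in S}\big(\ell\,\one\{\chi_i=t\}-1\big)\mathsf B_i.
\]
Lemma \ref{lem:bern}(i), with $a=\sqrt2\,\ell\lambda$, shows that with probability at least $3/4$ over the labels,
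\[
\max_{t\le\ell}\|\mathsf A_t-\mathsf A\|\le\xi:=C\lambda\log M.
\]
Fix labels for which both this bound and the conclusion of Lemma \ref{lem:chain} hold.

Since $\deg f\le j$, every factor in $\mathsf A_1\cdots\mathsf A_\ell f$ acts by multiplication. For $g\in\mathcal H_{j+\ell}$, consider the vectors of polynomials
\[
P=(f_a\,w_{i_1}w_{i_3}\cdots w_{i_{\ell-1}}),\qquad Q=(g_{a'}\,w_{i_2}w_{i_4}\cdots w_{i_\ell}).
\]
They are indexed by the rows and the columns of $\mathbf V$ respectively, and an entry is set to zero unless each of its indices $i_t$ lies in $S\cap J_t$. Their degrees are at most $\ell^3+1+\ell/2\le D$. Repeated use of \eqref{eq:pe} gives $\pn P^2\le K^{\ell/2}$ and $\pn Q^2\le K^{\ell/2}\pn g^2$. Hence
\[
\dotp g{\mathsf A_1\cdots\mathsf A_\ell f}_\sim=\ell^\ell\dotp P{\mathbf VQ}_\sim\le\ell^\ell\sqrt b\,(CKb\log M)^{\ell/2}\pn g.
\]
Replacing the factors of $\mathsf A^\ell$ one at a time, and using \eqref{eq:power} and $b\le M$, we arrive at
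\[
z_j^\ell\le\sqrt M\,(C\lambda\log M)^\ell+\ell\xi(z_{j+\ell}+\xi)^{\ell-1}.
\]
If $z_j\le\xi$, then \eqref{eq:class} holds. Otherwise, \eqref{eq:pigeon} bounds the last term by $\ell2^\ell M^{1/\ell}\xi z_j^{\ell-1}$. One of the two terms on the right is at least $z_j^\ell/2$, and in either case $z_1\le z_j\le C\lambda M^{1/\ell}\log M$. This proves \eqref{eq:class}, and with it Lemma \ref{lem:shell}. \qed

\subsubsection{Finishing the proof of Lemma \ref{lem:head}.}

The loss $F$ is subadditive, so we may treat groups of observations separately. Let $\Lambda=32\log_2(2d)$.

\emph{The case $|\bar X_i|^2\le\sqrt n$.} Define $\mathcal S_0B=n\E\dotp{XX^T}BXX^T$ and
\[
\zeta_i'=(\mathcal S_0+n\,\mathrm{Id})^{-1/2}(\bar X_i\bar X_i^T)\,\one\{|\bar X_i|^2\le\sqrt n\}.
\]
Then $\|\zeta_i'\|_F\le1$ and $\sum_i\E\,\zeta_i'\otimes\zeta_i'\preceq\mathrm{Id}$. By Lemma \ref{lem:bern}(ii), $\|\sum_i\zeta_i'\otimes\zeta_i'\|\le C\Lambda$ with probability at least $15/16$. As in \eqref{eq:top}, these observations contribute at most $C\sqrt{K\Lambda n(\Gamma+1)}\le C\Lambda n\Delta$.

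\emph{The case $|\bar X_i|^2>\sqrt n$.} Put $b_j=2^{-j}r\tau$. The remaining observations lie in the shells
\[
\mathcal D_j=\{x:\ b_j/2<|x|^2\le b_j\},\qquad j\ge0,\quad b_j>\sqrt n.
\]
By \eqref{eq:levels}, there are at most $\log_2(2d)$ such shells. Let $\pi_j=\Prob(X\in\mathcal D_j)$ and $p_j=(r/b_j)^{q/2}$, so that $p_j\ge s/n$. Markov's inequality gives $\pi_j\le16\min(1,p_j)$ and $n\pi_j\le4r^2$. With probability at least $15/16$, the number $N_j$ of observations in $\mathcal D_j$ is at most $\Lambda n\pi_j$ for every $j$.

Condition on which observations fall in which shell. Those in $\mathcal D_j$ are then i.i.d.\ with the conditional law of $X$. For $|u|=1$, H\"older's inequality gives
\[
N_j\,\E\big[\dotp Xu^4\,\big|\,X\in\mathcal D_j\big]\le\Lambda n\pi_j^{1-4/q}\le v_j:=4\Lambda n\min(1,p_j)^{1-4/q}.
\]
The pseudo-expectation of the left side is at most $\Lambda n\Gamma$, because $\tE\dotp xu^4\ge0$ for every $x$.

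Apply Lemma \ref{lem:shell} to the vectors $v_j^{-1/4}X_i$, with $b=\max(1,b_j/\sqrt{v_j})$ and $M=Cd^3$. This choice is admissible. First, $N_j\le4\Lambda r^2\le M$. Second, $b\le r$: if $p_j\ge1$ then $b_j\le r$, and otherwise $b_j/\sqrt{v_j}\le r/\sqrt{np_j}\le r$. If the constant in $M$ is large, then outside an event of probability $1/16$, every shell contributes at most
\begin{equation}\label{eq:contrib}
CM^{1/\ell}\log^3M\,\Big(Kv_j+Kb_j\sqrt{v_j}+\Big\|\sum_{i\le n}|\bar X_i|^2\bar X_i\bar X_i^T\Big\|+K\Lambda n\Gamma\Big)^{1/2}.
\end{equation}

By Lemma \ref{lem:bern}(ii) with $a=rn$, the matrix norm in \eqref{eq:contrib} is at most $C\Lambda rn$ with probability at least $15/16$. Also, $Kv_j\le8\Lambda kn$. Finally, using $b_j=rp_j^{-2/q}$, $q\le8$, $p_j\ge s/n$ and $kr\le s^{3/2}$, we find that
\[
Kb_j\sqrt{v_j}\le4kr\sqrt{\Lambda n}\;p_j^{1/2-4/q}\le4\sqrt\Lambda\,n^2\Big(\frac sn\Big)^{2-4/q}.
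\]
Thus \eqref{eq:contrib} is at most $Cd^{3/\ell}\Lambda^4n\Delta$. Summing over the shells and recalling that $\ell\ge4/\eps$, we obtain the bound $Cd^\eps n\Delta$. The four exceptional events have total probability at most $1/4$. \qed

\begin{thebibliography}{99}\small
\bibitem{AZ} P. Abdalla and N. Zhivotovskiy (2026). Covariance estimation: optimal dimension-free guarantees for adversarial corruption and heavy tails. \emph{J. Eur. Math. Soc.} 28, 1809--1847.
\bibitem{BLNV} A. Bandeira, K. Lucca, P. Nizi\'c-Nikolac and R. van Handel (2025). Matrix chaos inequalities and chaos of combinatorial type. \emph{STOC}.
\bibitem{Bou} O. Bousquet (2002). A Bennett concentration inequality and its application to suprema of empirical processes. \emph{C. R. Math.} 334.
\bibitem{CHKRT} Y. Cherapanamjeri, S. Hopkins, T. Kathuria, P. Raghavendra and N. Tripuraneni (2020). Algorithms for heavy-tailed statistics: regression, covariance estimation, and beyond. \emph{STOC}; arXiv:1912.11071.
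\bibitem{DHPT} I. Diakonikolas, S. Hopkins, A. Pensia and S. Tiegel (2025). SoS certificates for sparse singular values and their applications: robust statistics, subspace distortion, and more. \emph{STOC}.
\bibitem{DKP} I. Diakonikolas, D. Kane and A. Pensia (2020). Outlier robust mean estimation with subgaussian rates via stability. \emph{NeurIPS}.
\bibitem{DKS} I. Diakonikolas, D. Kane and A. Stewart (2017). Statistical query lower bounds for robust estimation of high-dimensional Gaussians and Gaussian mixtures. \emph{FOCS}.
\bibitem{GMW} L. Goldstein, S. Minsker and X. Wei (2016). Structured signal recovery from non-linear and heavy-tailed measurements. arXiv:1609.01025.
\bibitem{Hop} S. Hopkins (2020). Mean estimation with sub-Gaussian rates in polynomial time. \emph{Ann. Statist.} 48.
\bibitem{HSSS} S. Hopkins, T. Schramm, J. Shi and D. Steurer (2016). Fast spectral algorithms from sum-of-squares proofs: tensor decomposition and planted sparse vectors. \emph{STOC}.
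\bibitem{KSS} P. Kothari, J. Steinhardt and D. Steurer (2018). Robust moment estimation and improved clustering via sum of squares. \emph{STOC}.
\bibitem{LT} M. Ledoux and M. Talagrand (1991). \emph{Probability in Banach Spaces}. Springer.
\bibitem{MW} C. Mao and A. Wein (2021). Optimal spectral recovery of a planted vector in a subspace. arXiv:2105.15081.
\bibitem{MZ} S. Mendelson and N. Zhivotovskiy (2020). Robust covariance estimation under $L_4$--$L_2$ norm equivalence. \emph{Ann. Statist.} 48.
\bibitem{Min} S. Minsker (2018). Sub-Gaussian estimators of the mean of a random matrix with heavy-tailed entries. \emph{Ann. Statist.} 46.
\bibitem{OR} R. Oliveira and Z. Rico (2022). Improved covariance estimation: optimal robustness and sub-Gaussian guarantees under heavy tails. arXiv:2209.13485.
\bibitem{Tal} M. Talagrand (1995). Concentration of measure and isoperimetric inequalities in product spaces. \emph{Publ. Math. IH\'ES} 81.
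\bibitem{Tik} K. Tikhomirov (2018). Sample covariance matrices of heavy-tailed distributions. \emph{Int. Math. Res. Not.}
\bibitem{Tropp} J. Tropp (2012). User-friendly tail bounds for sums of random matrices. \emph{Found. Comput. Math.} 12.
\bibitem{ZSWB} I. Zadik, M. J. Song, A. Wein and J. Bruna (2022). Lattice-based methods surpass sum-of-squares in clustering. \emph{COLT}.
\end{thebibliography}

\appendix
\section{Auxiliary results.}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:gamma}]
Assume that $\sigma=1$.

(a) Let $W(u)=\E\dotp Xu^2XX^T$. By \eqref{eq:mom}, $W(x)\preceq|x|^2I$ for each fixed $x$, so $|x|^2|u|^2-\dotp u{W(x)u}$ is a sum of squares in $u$. Since $\|W(u)\|_F^2=\E\big[\dotp Xu^2\dotp u{W(X)u}\big]$, it follows that
\[
\tE\|W(u)\|_F^2\le\E\big[|X|^2\,\tE\dotp Xu^2\big]\le r.
\]
The Cauchy--Schwarz inequality now gives $\tE[\E\dotp Xu^4]=\tE\dotp{W(u)}{uu^T}\le\sqrt r$.

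(b) For $h=4$, apply $\tE$ to the certificate. For $h=8$, use in addition the inequality $(\tE[\E\dotp Xu^4])^2\le\tE[\E\dotp Xu^8]$.

(c) The polynomials $A=\dotp u\theta^2$ and $B=|u|^2-A$ are sums of squares. Expand $\dotp Xu^h$ along $\theta$ and $\theta^\perp$. The odd terms have mean zero, so $\E\dotp Xu^h=\sum_ic_iA^iB^{h/2-i}$ with $c_i\ge0$. For $d\ge2$, evaluation at $A=B=1/2$ gives $\sum_ic_i\le2^{h/2}$; the case $d=1$ is trivial. Hence $2^{h/2}(A+B)^{h/2}-\E\dotp Xu^h$ is a polynomial in $A$ and $B$ with nonnegative coefficients, and is a sum of squares.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:lowdeg}]
Put $J=\lfloor L^{1/6}\rfloor$. Let $h_j$ be the orthonormal Hermite polynomials, and let
\[
a_j=\E h_j\big((g+\beta)/\sqrt2\big)=2^{-j/2}\,\E h_j(\beta).
\]
Then $a_0=1$ and $a_1=a_2=a_3=0$. The absolute values of the coefficients of $h_j$ sum to at most $\sqrt{j!}$, and $\E|\beta|^i\le\eta^{1-j/2}$ when $0\le i\le j$ and $j\ge4$. Therefore $a_j^2\le\eta^2(J/\eta)^j$ for $4\le j\le J$.

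Given $\theta$, the likelihood ratio at $(x_1,\dots,x_m)$ is $\prod_{i\le m}\sum_ja_jh_j(\dotp\theta{x_i})$. Under $H_0$,
\[
\E\,h_j(\dotp\theta{x_i})\,h_{j'}(\dotp{\theta'}{x_i})=\one\{j=j'\}\dotp\theta{\theta'}^j.
\]
Let $\mathsf L$ be the projection of the averaged likelihood ratio onto polynomials of degree at most $J$. With $\theta,\theta'$ independent and uniform on the sphere,
\[
\E_{H_0}\mathsf L^2=\sum_{j_1+\dots+j_m\le J}\E\dotp\theta{\theta'}^{j_1+\dots+j_m}\prod_{i\le m}a_{j_i}^2.
\]
For $t\le J$ we have $\E\dotp\theta{\theta'}^t\le(J/d)^{t/2}$. Put $y=J^{3/2}/(\eta\sqrt d)$, and note that $y\le L^{-3/4}\le1/2$. Then
\[
\E_{H_0}\mathsf L^2\le\Big(1+\eta^2\sum_{j\ge4}y^j\Big)^m\le\exp(2m\eta^2y^4)=\exp\Big(\frac{2mJ^6}{\eta^2d^2}\Big)\le e^{2/L}.
\]
Since $\E_{H_1}\psi-\E_{H_0}\psi=\E_{H_0}(\mathsf L-1)(\psi-\E_{H_0}\psi)$, the claim follows from the Cauchy--Schwarz inequality.
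\end{proof}

\end{document}
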